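\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\K}{{\mathbb K}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Mor}{\operatorname{Mor}}

\begin{document}

\title[Bad primes in the Schubert calculus]{Transversality in the quantum
Schubert calculus fails exactly at the bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14N15, 14N35, 14M15, 14G17}
\keywords{enumerative geometry, transversality, Schubert variety, bad prime}

\begin{abstract}
We show that the genus zero quantum Schubert calculus of a simple algebraic
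group is enumerative in characteristic $p$ if and only if $p$ is good.
At every bad prime we construct a problem all of whose solutions are multiple.
In particular, Sottile's transversality conjecture fails in characteristic 2
for every simple group not of type $A$, and in characteristic 3 for $G_2$.
When all but two of the conditions have codimension 1, the exact requirement
is weaker: $p$ must exceed the multiplicity of every bond in the Dynkin diagram.
\end{abstract}

\maketitle

\section*{Introduction}

The intersection numbers and Gromov--Witten invariants of a flag variety $G/P$
do not depend on the ground field. Whether they count distinct solutions may.
Over $\C$ they do, by Kleiman's transversality theorem~\cite{Kl}, but that
theorem is false in positive characteristic.

Sottile~\cite{So} proved that general simple (codimension 1) Schubert varieties
nevertheless meet a given Schubert variety transversally in four families of
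spaces: Grassmannians, flag manifolds of type $A$, orthogonal Grassmannians
away from characteristic 2, and spaces of rational curves in Grassmannians.
He conjectured that zero-dimensional intersections of general Schubert varieties
are transverse in every $G/P$. He also suggested that the quantum Schubert calculus is
always enumerative, setting aside in both cases the orthogonal groups in
characteristic 2. Vakil~\cite{Va} and Belkale~\cite{Be1} proved the conjecture
for Grassmannians, and Belkale~\cite{Be2} proved its quantum analog for
Grassmannians. Recently Hodges and Yin~\cite[Theorem 1.3]{HY} proved the
conjecture for all flag varieties of type $A$.

We decide, for each simple group $G$, in which characteristics the quantum
Schubert calculus of all its flag varieties is enumerative. These are exactly
the good characteristics. The main work is to show that transversality fails at
\emph{every} bad prime. For $B_2$ and $G_2$ this follows from familiar
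accidents of small characteristic. The other failures are of a different kind,
as they cannot be seen with simple Schubert varieties. For example, there is a
nonzero three-point invariant counting curves of degree 7 on a
104-dimensional flag variety of $E_8$ for which, in characteristic 5, every
curve occurs with multiplicity divisible by 5. We also find the exact range of
Sottile's theorem on simple Schubert varieties, for all $G/P$ and all degrees.

Section 1 contains the statements. In Section 2 we reduce the construction of
counterexamples to linear algebra, which is carried out in Section 3.
Section 4 treats good primes, by adapting the argument of Laumon, Faltings, and
Ginzburg~\cite{La,Fa,Gi} that the global nilpotent cone is isotropic.
Section 5 treats simple Schubert conditions.

\section{Statement of results}

Let $\K$ be an algebraically closed field of characteristic $p>0$ and $G$ a
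simple algebraic group, which we may take to be simply connected.
The \emph{bad} primes are $2$ if $G$ is not of type $A$, also $3$ if $G$ is
exceptional, and also $5$ if $G$ is $E_8$. All other primes are \emph{good}.

Let $X=G/P$, where $P$ is a (reduced) parabolic subgroup, and let $\B$ be the
variety of Borel subgroups, or \emph{flags}. Write $O_w$ for the $G$-orbits on
$X\times\B$. The fibre $\Omega_w(B)\subset X$ of $O_w$ over $B$ is a
\emph{Schubert cell}. The space $M_d$ of maps $f\colon\PP^1\to X$ of an
effective degree $d$ is smooth, with tangent space $H^0(f^*TX)$, and $M_0=X$.

A \emph{Schubert problem} for $G$ is a list $(P,d;w_1,\dots,w_s)$.
Given distinct points $t_1,\dots,t_s\in\PP^1$ and flags $B_1,\dots,B_s$, its
\emph{solutions} form the scheme
\[
   \{f\in M_d\mid f(t_i)\in\Omega_{w_i}(B_i)\mbox{ for }i=1,\dots,s\}\,.
\]
A solution $f$ is \emph{transverse} if the evaluation map
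\begin{equation}\label{eq:ev}
  H^0(f^*TX)\ \longrightarrow\
  \bigoplus_{i=1}^s T_{f(t_i)}X\big/T_{f(t_i)}\Omega_{w_i}(B_i)
\end{equation}
is surjective. The problem is \emph{classical} if $d=0$, and
\emph{zero-dimensional} if the codimensions of the cells sum to $\dim M_d$.
All of this makes sense over $\mathbb Z$. The \emph{intersection number} of a
zero-dimensional problem is its number of solutions for general flags over
$\C$. This is a Gromov--Witten invariant, independent of the $t_i$~\cite{FP}.

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[(i)] The prime $p$ is good for $G$.
\item[(ii)] For any distinct $t_1,\dots,t_s$, there is a dense open subset of
  $\B^s$ over which every solution of every Schubert problem with $s$
  conditions is transverse.
\item[(iii)] For general flags, the number of distinct solutions of every
  zero-dimensional Schubert problem equals its intersection number.
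\end{enumerate}
If $p$ is bad, there is a zero-dimensional problem with positive intersection
number such that, for general flags, every solution has multiplicity divisible
by $p$.
\end{thm}

\begin{thm}\label{thm:classical}
If $p=2$ and $G$ is not of type $A$, or if $p=3$ and $G$ is $G_2$, then the
problem in the last assertion of Theorem~$\ref{thm:main}$ may be taken to be
classical.
\end{thm}

These theorems decide Sottile's conjecture for $G$, which concerns only $d=0$,
except for five pairs $(G,p)$: the groups $F_4,E_6,E_7,E_8$ with $p=3$, and
$E_8$ with $p=5$. For those pairs our counterexamples have positive degree, and
we do not know if there are classical ones.

A condition is \emph{simple} if its cell has codimension 1. Let $m$ be $1$ in
types $A,D,E$, let it be $2$ in types $B,C,F_4$, and $3$ in type $G_2$.

\begin{thm}\label{thm:simple}
The following holds if and only if $p>m$. For every zero-dimensional Schubert
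problem for $G$ in which all but at most two conditions are simple, all
solutions are transverse when the flags and the points $t_i$ are general.
\end{thm}

This extends~\cite[Theorem 1.1]{So}. It applies to types $D$ and $E$ in every
characteristic, and to all five pairs above.

\section{The method of defective problems}

Fix a Schubert problem and the points $t_i$. Let
\[
  Y\ :=\ \{(f,B_1,\dots,B_s)\mid (f(t_i),B_i)\in O_{w_i}\mbox{ for all }i\}
  \ \stackrel{\pi}{\longrightarrow}\ \B^s\,.
\]
Then $Y$ is smooth, being a bundle over $M_d$ whose fibres are products of orbits.
The fibres of $\pi$ are the schemes of solutions. Since $O_w\to\B$ is smooth,
the kernel and cokernel of $d\pi$ are those of~\eqref{eq:ev}.

\begin{lemma}\label{lem:number}
For general flags over $\K$, the solutions of a zero-dimensional problem form a
finite scheme whose length is the intersection number. This scheme is unchanged
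if the cells are replaced by their closures.
\end{lemma}

\begin{proof}
Lift the $t_i$ to the ring $R$ of Witt vectors of $\K$. Let $\overline M$ be the
stack over $R$ of $s$-pointed genus zero stable maps to $X\times\PP^1$ of degree
$(d,1)$ whose $i$th marked point lies over $t_i$. It is proper~\cite{AO} and
contains $M_d$ as an open substack. As $TX$ is globally generated, the locus of
curves with $k$ nodes has dimension $\dim M_d-k$ in each fibre.

The dimension statement in Kleiman's theorem~\cite{Kl} holds in every
characteristic. Thus for general flags over $\K$, only finitely many points of
$\overline M$ satisfy the closed Schubert conditions, and all of them are maps
in $M_d$ with values in the cells. Lift the flags to $R$ so that they are general
over its fraction field. The closed conditions define a proper substack
$S\subset\overline M$. Its special fibre lies in the open locus just described,
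so all of $S$ does. Hence $S$ is a finite $R$-scheme. It is locally defined by
$\dim M_d$ equations in a smooth $R$-scheme of that relative dimension, so it is
flat. Its generic fibre is reduced by Kleiman's theorem, and the lemma follows.
\end{proof}

In the rest of this section and the next, either $d=0$, or else $s=3$ and the
points are $0,\infty,1$. Call a problem \emph{$p$-defective} if
\begin{enumerate}
\item[(A)] over $\C$, the map $d\pi$ is injective at some point of $Y$, and
\item[(B)] over $\K$, it is injective at no point of $Y$.
\end{enumerate}
Such a problem may be overdetermined, with no solutions for general flags.
The next proposition removes this difficulty using the geometric form of the
divided difference operators.

\begin{prop}\label{prop:relax}
If $G$ has a $p$-defective problem, then it has a zero-dimensional one with the
same $P$, $d$, and $s$. The latter has positive intersection number, and for
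general flags over $\K$ each of its solutions has multiplicity divisible by $p$.
\end{prop}

\begin{proof}
By (A), $\dim Y\leq\dim\B^s$. Suppose the inequality is strict.
Over $\C$, let $Y_0$ be a component of $Y$ on which $\pi$ is generically finite,
and let $Z\neq\B^s$ be the closure of its image. Each index $i$ and simple root
$\alpha$ give a $\PP^1$-fibration $\rho$ of $\B^s$, which replaces $B_i$ by the
minimal parabolic subgroup of type $\alpha$ containing it. Any two points of
$\B^s$ are joined by a chain of fibres of these maps. We may therefore choose $\rho$ so
that $Z$ is not a union of its fibres. Then $\rho|_Z$ is generically finite.

Consider the corresponding $\PP^1$-fibration of $X\times\B$. By the Bruhat
decomposition, either $O_{w_i}$ is dense in each fibre that it meets, or it
meets each such fibre in one point and the rest of the fibre lies in a single
orbit $O_{w'}$. The first alternative would make $Z$ a union of fibres of
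$\rho$, so the second holds. Replace $w_i$ by $w'$ to obtain a new problem
$\pi'\colon Y'\to\B^s$. Moving the $i$th flag along its fibre to the
distinguished point makes $Y'$ an ${\mathbb A}^1$-bundle over $Y$.

The map $\pi'$ embeds each of these affine lines in a fibre of $\rho$, and
$\rho\pi$ is generically finite on $Y_0$. So $\pi'$ is generically finite on the
component over $Y_0$, and (A) holds by generic smoothness.
Over $\K$, take a point of $Y'$ with $i$th flag $B_i'$, and let $B_i$ be the
$i$th flag of its image in $Y$. The cells $\Omega_{w_i}(B_i)$ and
$\Omega_{w'}(B_i')$ both lie in the orbit of $f(t_i)$ under the minimal
parabolic subgroup containing $B_i$ and $B'_i$, and the second is open in this
orbit. Hence
$T_{f(t_i)}\Omega_{w_i}(B_i)\subset T_{f(t_i)}\Omega_{w'}(B'_i)$.
The kernel of~\eqref{eq:ev} can only grow, so (B) holds.

Repeating this, we reach a zero-dimensional $p$-defective problem. Its
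intersection number is positive by (A), so it has solutions for general flags
over $\K$ by Lemma~\ref{lem:number}. By (B), every component of $Y$ which
dominates $\B^s$ is inseparable over $\B^s$. Its inseparable degree is the
multiplicity of each point in its general fibre.
\end{proof}

\begin{lemma}\label{lem:levi}
Suppose that the Dynkin diagram of $H$ is a subdiagram of that of $G$.
If $H$ has a $p$-defective problem, then so does $G$, and if the first is
classical, then so is the second.
\end{lemma}

\begin{proof}
Let $Q\subset G$ be a parabolic subgroup whose Levi quotient has type $H$.
The given flag variety of $H$ is a fibre $Q/P$ of a projection $G/P\to G/Q$.
Its Schubert cells are Schubert cells of $G/P$ for Borel subgroups of $Q$, and
curves of the given class lie in fibres. For the resulting problem on $G/P$ we
have $Y=G\times^QY_H$, and $\pi$ is $G\times^Q\pi_H$ followed by the closed
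embedding $G\times^Q\B_H^s\hookrightarrow\B^s$. So $d\pi$ and $d\pi_H$ have the
same kernels.
\end{proof}

We now give a criterion for a three-point problem to be defective. It compares
the tangent space with its graded pieces under a Levi subgroup, an idea
used by Belkale and Kumar~\cite{BK}.

Fix a maximal torus $T$ and a simple root $\alpha$, and grade
$\g=\bigoplus_k\g_k$ by the coefficient of $\alpha$. Let $P$ and $L$ have Lie
algebras $\fp=\g_{\leq0}$ and $\fl=\g_0$. The tangent space of $X$ at its base
point $o$ is $\bigoplus_{k\geq1}\g_k$. For a coweight $y$ and $k\geq1$, let
$V_k(y)\subset\g_k$ be the sum of the root spaces with $\beta(y)\geq0$. It is
stable under the parabolic subgroup $L_y\subset L$ whose roots are those
nonnegative on $y$. Perturb $y$ slightly in the direction of the fundamental
coweight of $\alpha$, and then much more slightly in a generic direction. The roots
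positive on the result define a Borel subgroup $B_y$ with $B_y\cap L\subset L_y$ and
\[
   T_o(B_y\cdot o)\ =\ \bigoplus_{k\geq1}V_k(y)\,.
\]
Let $w(y)$ index the orbit of $(o,B_y)$.

Let $y_0,y_\infty,y_1$ be coweights. Let $\lambda$ be an element of the coroot
lattice in which $\alpha^\vee$ has coefficient $d\geq0$. For a root $\beta$ set
\begin{equation}\label{eq:n}
  n(\beta)\ :=\ \beta(\lambda)+1-\#\{t\in\{0,\infty\}\mid\beta(y_t)<0\}\,.
\end{equation}
Let $S_k\subset\g_k$ be the sum of the root spaces with $n(\beta)=1$, and write
$V_k$ for a general $L$-translate of $V_k(y_1)$.

\begin{prop}\label{prop:criterion}
Suppose that $n(\beta)\geq0$ for the roots of $L$ and $n(\beta)\leq1$ for the
roots of positive degree. Suppose that $S_k\cap V_k=0$ over $\C$ for all
$k\geq1$, but $S_1\cap V_1\neq0$ over $\K$. Then the problem
$(P,d;w(y_0),w(y_\infty),w(y_1))$ is $p$-defective.
\end{prop}

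\begin{proof}
Let $E_\lambda$ be the $L$-bundle on $\PP^1$ induced from the $T$-bundle in which
a character $\beta$ has degree $\beta(\lambda)$. Let $\mathcal M$ be the stack of
$L$-bundles $E$ with the same class in $\pi_1(L)=\mathbb Z$ as $E_\lambda$,
together with a reduction to $L_{y_t}$ of the fibre at each $t\in\{0,\infty,1\}$.
The stack of $L$-bundles of a given class is smooth and connected~\cite{Ho},
so $\mathcal M$ is irreducible. The reductions determine subspaces of type
$V_k(y_t)$ in three fibres of the vector bundle $E(\g_k)$. Let $H_k$ be the space
of sections with values in these subspaces. Its dimension is upper
semicontinuous on $\mathcal M$.

A point of $Y$ determines the $P$-bundle $F=f^*G$, hence an $L$-bundle $E$, and
the three flags determine reductions. This is a morphism $Y\to\mathcal M$.
The bundle $f^*TX=F(\g/\fp)$ has a filtration with quotients $E(\g_k)$ which
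begins with the subbundle $E(\g_1)$. The tangent spaces to the cells induce the
given subspaces in these quotients. Thus
\begin{equation}\label{eq:H}
  H_1\subset\ker d\pi\,,\qquad\mbox{and}\qquad
  \ker d\pi=0\ \mbox{ if all }H_k=0\,.
\end{equation}

Give $E_\lambda$ the standard reductions at $0$ and $\infty$. The sheaf of
infinitesimal automorphisms of this object is the sum of a trivial bundle and the
bundles $\OO(n(\beta)-1)$ for the roots $\beta$ of $L$. It has $H^1=0$, so the
object is rigid. Adding an arbitrary reduction at $1$ therefore gives a dense
open substack of $\mathcal M$. The sections of $E_\lambda(\g_k)$ which satisfy
the conditions at $0$ and $\infty$ are the sections of
$\bigoplus_\beta\OO(n(\beta)-1)$, summed over the roots of $\g_k$. Evaluation at
$1$ identifies them with $S_k$. Hence $H_k\simeq S_k\cap V_k$ at a general point
of $\mathcal M$.

Over $\K$, semicontinuity gives $H_1\neq0$ everywhere, and (B) follows
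from~\eqref{eq:H}. For (A), it is enough to see that $Y\to\mathcal M$ is dominant.
First, $Y$ is nonempty, as $M_d$ contains the $d$-fold covers of a line.
The differential of $f\mapsto E$ is the composition
\[
  H^0(F(\g/\fp))\ \longrightarrow\ H^1(F(\fp))\ \longrightarrow\ H^1(E(\fl))\,.
\]
The first map is onto because $F(\g)$ is trivial, and the second because
$\PP^1$ is a curve. Finally, moving each flag by the stabilizer of $f(t)$
produces every reduction at $t$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:classical} at bad primes}

We construct $p$-defective problems for the following pairs $(G,p)$:
\[
 (B_2,2),\ (G_2,2),\ (G_2,3),\ (D_4,2);\qquad (F_4,3),\ (E_6,3),\ (E_8,5)\,.
\]
The first four are classical. Every connected Dynkin diagram not of type $A$
contains $B_2$, $G_2$, or $D_4$, and both $E_7$ and $E_8$ contain $E_6$.
By Lemma~\ref{lem:levi} and Proposition~\ref{prop:relax}, these examples prove
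Theorem~\ref{thm:classical} and the last assertion of Theorem~\ref{thm:main}.
With Lemma~\ref{lem:number}, they show that (iii) implies (i).

\subsection{The groups $B_2$ and $G_2$}\label{sec:rank2}
Here $P$ is maximal, and the problem is to intersect $\dim X$ Schubert divisors.
These are ample, so (A) holds by Kleiman's theorem. For (B) we find at each
$x\in X$ a direction tangent to all Schubert divisors through $x$.

For $p=2$, let $X$ be the smooth quadric of dimension 3 for $B_2$, or of
dimension 5 for $G_2$. Its Schubert divisors are its tangent hyperplane sections.
In characteristic 2, all tangent hyperplanes of the quadric
$x_0^2+x_1x_2+x_3x_4+\dotsb=0$ contain the point $[1,0,\dots,0]\notin X$.
The line joining this point to $x$ gives the required direction.

For $G_2$ and $p=3$, let $X\subset\PP(\g)$ be the orbit of a long root vector
$e_\theta$. The Schubert divisors are cut out by the translates of a long root
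coordinate on $\g$. In characteristic 3 the short root vectors generate a
$G$-stable ideal containing no long root vector, so all these linear forms
vanish on that ideal. The tangent space to the cone over $X$ at $e_\theta$
contains $[e_{-\beta},e_\theta]=\pm e_{\theta-\beta}$, where $\beta$ and
$\theta-\beta$ are short roots. This is the required direction.

\subsection{The group $D_4$}
Let $\gamma$ be the central simple root and $\alpha_1,\alpha_2,\alpha_3$ the
others. Let $P$ be the standard parabolic subgroup whose Levi subgroup has roots
$\pm\gamma$. The cotangent space of $X$ at $o$ is isomorphic as a $P$-module to the
nilradical $\fn=\fn_1\oplus\fn_2\oplus\fn_3$, graded by the sum of the
coefficients of the $\alpha_j$. Let $V$ be the standard representation of the
Levi factor $SL_2$. Then
$\fn_1=V\otimes\langle\epsilon_1,\epsilon_2,\epsilon_3\rangle$ and
$\fn_3\simeq V$, and $\fn_2$ has a basis $\epsilon_{jk}=\epsilon_{kj}$
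($j\neq k$) with
\[
  [v\otimes\epsilon_j,\,v'\otimes\epsilon_k]\ =\ (v\wedge v')\,\epsilon_{jk}\,.
\]
For $j=k$ this bracket is zero.

Let $B$ be the Borel subgroup whose roots are positive under
$\alpha_j\mapsto1$, $\gamma\mapsto-5/2$. The conormal space at $o$ to the cell
$B\cdot o$ is the sum of the root spaces of $\alpha_1,\alpha_2,\alpha_3$, and
$\gamma+\alpha_1+\alpha_2+\alpha_3$. Consider the classical problem given by
three cells of this type. The map $d\pi$ is injective exactly when the three
corresponding $P$-translates of this conormal space span $\fn$.

The $i$th translate is spanned by a line in $\fn_3$ and by three vectors which,
modulo $\fn_3$, are
\[
  v_i\otimes\epsilon_j+\sum_{k\neq j}(x_{ik}\wedge v_i)\,\epsilon_{jk}\,,
  \qquad j=1,2,3\,.
\]
Here $v_i\in V$ records the Levi part of the translation, and the $x_{ik}\in V$
record its unipotent part. For general translates, the three lines span $\fn_3$,
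and we may scale the $v_i$ so that $v_1+v_2+v_3=0$. Set
$c_k:=\sum_i x_{ik}\wedge v_i$. The nine vectors project onto $\fn_1$, and their
combinations lying in $\fn_2$ are spanned by the three sums
$\sum_{k\neq j}c_k\epsilon_{jk}$. So the translates span $\fn$ exactly when
\[
  \det\begin{pmatrix}c_2&c_3&0\\c_1&0&c_3\\0&c_1&c_2\end{pmatrix}
  \ =\ -2c_1c_2c_3\ \neq\ 0\,.
\]
This holds for general translates over $\C$. In characteristic 2 it fails for
general translates, so no three translates span. The problem is 2-defective.

\subsection{The groups $F_4$ and $E_6$}
Grade $E_6$ by its trivalent node. The derived group of $L$ is
$SL(A)\times SL(B)\times SL(C)$, where $A,B,C$ now denote vector spaces of
dimensions $2,3,3$. Write a coweight as $(a;b;c)$, and let $|a|,|b|,|c|$ be the
sums of the coordinates. The graded pieces and their roots are
\[
\begin{array}{ll}
 \g_1=A\otimes B\otimes C:\quad& a_i+b_j+c_k\,,\\
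 \g_2=B^*\otimes C^*:& |a|+|b|+|c|-b_j-c_k\,,\\
 \g_3=A:& |a|+|b|+|c|+a_i\,.
\end{array}
\]
We use the following coweights, which have $b=c$ and are listed as $(a;b)$:
\[
\begin{array}{ll}
 \lambda=(1,1;\,0,0,-1)\,,& y_0=(1,2;\,-2,-1,0)\,,\\
 y_1=(1,0;\,0,0,-1)\,,\quad& y_\infty=(2,1;\,-1,-2,0)\,.
\end{array}
\]
As $\lambda$ is fixed by the diagram automorphism, it lies in the coroot lattice.
It has degree $d=2$. Formula~\eqref{eq:n} shows that the inequalities of
Proposition~\ref{prop:criterion} hold, that $S_3=0$, and that $S_1$ and $S_2$ are
spanned by the basis tensors with these indices:
\[
  S_1:\ 111,\,123,\,132,\,222,\,213,\,231\,;\qquad S_2:\ 12,\,21,\,33\,.
\]

The spaces $V_k$ are determined by general hyperplanes in $A$, $B$, and $C$.
After rescaling the bases, each hyperplane is defined by the vanishing of the sum
of the coordinates. Then $V_1$ consists of the arrays $(\eta_{ijk})$ in which
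each slice, obtained by fixing one index, has sum zero. The space $V_2$ consists
of the matrices of the form $(r_j+r'_k)$. If such a matrix lies in $S_2$, then
its entries $11,13,23,22,32,31$ vanish. This forces all the $r_j$ and $-r'_k$ to be
equal, so $S_2\cap V_2=0$.

For $\eta\in S_1$, the six slice conditions from $B$ and $C$ say exactly that
\[
  \eta_{111}=\eta_{123}=\eta_{132}=-\eta_{222}=-\eta_{213}=-\eta_{231}\,.
\]
The two conditions from $A$ both become $3\eta_{111}=0$. Thus $S_1\cap V_1$ is zero
over $\C$ and is a line in characteristic 3. By
Proposition~\ref{prop:criterion}, the problem is 3-defective.

For $F_4$, grade by the simple root with coefficient 3 in the highest root.
The pieces are $A\otimes S^2B$, $S^2B^*$, and $A$, with the roots above
restricted to $b=c$. Use the same coweights. Away from characteristic 2, the spaces
$S_k$ and $V_k$ consist of the symmetric tensors in those for $E_6$. The
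solution $\eta$ is symmetric, so this problem is also 3-defective.

\subsection{The group $E_8$}
Grade by the simple root with coefficient 5 in the highest root. The derived
group of $L$ is $SL(A)\times SL(C)$, where $A$ has basis $x_1,\dots,x_4$ and $C$
has basis $e_1,\dots,e_5$. Write a coweight as $(a;c)$. The pieces and their
roots are
\[
\begin{array}{ll}
 \g_1=A\otimes\Lambda^2C:& a_i+c_j+c_k\,,\\
 \g_2=\Lambda^2A\otimes C^*:\quad& a_i+a_{i'}+|c|-c_j\,,\\
 \g_3=A^*\otimes C:& |a|-a_i+|c|+c_j\,,\\
 \g_4=\Lambda^2C^*:& |a|+2|c|-c_j-c_k\,,\\
 \g_5=A:& |a|+2|c|+a_i\,.
\end{array}
\]
Take
\[
\begin{array}{ll}
 \lambda=(1,1,1,0;\,0,0,0,0,-1)\,,& y_0=(2,3,4,5;\,-4,-3,-2,-1,0)\,,\\
 y_1=(1,1,0,0;\,0,0,0,-1,-1)\,,\ & y_\infty=(2,1,0,2;\,0,-1,-1,-2,0)\,.
\end{array}
\]
Then $d=7$. By~\eqref{eq:n}, the inequalities of Proposition~\ref{prop:criterion}
hold, and $S_4$ is spanned by all basis vectors except those indexed by $14$ and
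$23$. For $k\leq3$, regard an element of $\g_k$ as a matrix whose rows are
indexed by the first tensor factor. The table lists the entries of each row which
may be nonzero in $S_k$.
\[
\begin{array}{c|l||c|l||c|l}
 \mbox{row}&S_1&\mbox{row}&S_2&\mbox{row}&S_3\\\hline
 1&12,13,14,23,35,45&12&2,3,4,5&1&3,4\\
 2&12,13,25,34,35   &13&1,4,5  &2&1,4,5\\
 3&15,24,34         &14&1,2,5  &3&1,2,3,5\\
 4&14,23            &23&1,2,5  &4&1,2,3,4\\
  &                 &24&2,3    & &\\
  &                 &34&4      & &
\end{array}
\]
The $V_k$ are determined by a general 2-plane $A'\subset A$ and a general
3-plane $C'\subset C$:
\begin{gather*}
 V_1=A\otimes\Lambda^2C'+A'\otimes(C'\wedge C)\,,\qquad
 V_2=\Lambda^2A'\otimes C^*+(A'\wedge A)\otimes C'^\perp\,,\\
 V_3=A'^\perp\otimes C'\,,\qquad V_4=\Lambda^2C'^\perp\,,\qquad V_5=0\,.
\end{gather*}
No Pl\"ucker coordinate of $A'$ or $C'$ vanishes. So a nonzero vector of
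$A'^\perp$ or $C'^\perp$ has at most one zero coordinate, and a nonzero vector of
$C'$ has at most two. Also $S_k\cap V_k=0$ for $k=4,5$.

An element of $S_3\cap V_3$ has all its rows in $C'$, so its first row vanishes.
It is then of the form $z\otimes v$, where $0\neq z\in A'^\perp$ has $z_1=0$, and
$v\in C'$. Rows 2 and 3 show that $v$ is supported on $\{1,5\}$, so $v=0$.

An element of $S_2\cap V_2$ has rows $r_{ii'}\equiv\Delta_{ii'}\mu$ modulo
$C'^\perp$, where $\mu\in C^*$ and the $\Delta_{ii'}$ are the Pl\"ucker
coordinates of $A'$. The vector $\Delta_{24}r_{34}-\Delta_{34}r_{24}\in C'^\perp$
vanishes in positions 1 and 5, so it is zero. As $r_{24}$ and $r_{34}$ have
disjoint supports, both vanish. Then all rows lie in $C'^\perp$. Every row except
$r_{12}$ has two zero coordinates, and so vanishes. Finally $r_{12}=0$, since
$x_1\wedge x_2\notin A'\wedge A$.

It remains to compute $S_1\cap V_1$. Write $e_{jk}:=e_j\wedge e_k$. Let $\kappa$
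be the projection of $\Lambda^2C$ to the line $\Lambda^2(C/C')$, regarded as a
linear form, and set $[jk]:=\kappa(e_{jk})\neq0$. The kernel of $\kappa$ is
$C'\wedge C$. Rescale the $x_i$ so that $x_3\equiv x_1+x_2$ and
$x_4\equiv zx_1+x_2$ modulo $A'$, for some scalar $z$. A tensor
$\sum x_i\otimes\omega_i$ lies in $V_1$ exactly when
\[
  \sigma:=\omega_1+\omega_3+z\omega_4\qquad\mbox{and}\qquad
  \tau:=\omega_2+\omega_3+\omega_4
\]
lie in $\Lambda^2C'$ and $\kappa(\omega_3)=\kappa(\omega_4)=0$. By the table,
these formulas identify $S_1$ with the pairs of bivectors $(\sigma,\tau)$ such that
\begin{equation}\label{eq:st}
  \sigma_{25}=\tau_{45}=0\,,\qquad\sigma_{24}=\tau_{24}\,,\qquad
  \sigma_{15}=\tau_{15}\,.
\end{equation}
Here $\omega_3=\sigma_{15}e_{15}+\sigma_{24}e_{24}+\sigma_{34}e_{34}$ and
$\omega_4=\tau_{14}e_{14}+\tau_{23}e_{23}$.

Contracting $e_i\wedge e_j\wedge e_k\wedge e_l$ with $\kappa$ gives an element of
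$\Lambda^2C'$,
\[
  h_{ijkl}:=[kl]e_{ij}-[jl]e_{ik}+[jk]e_{il}+[il]e_{jk}-[ik]e_{jl}+[ij]e_{kl}\,.
\]
The coefficients of $e_{24},e_{25},e_{45}$ show that
$h_{1234},h_{1235},h_{1345}$ form a basis of $\Lambda^2C'$. Thus the solutions
of~\eqref{eq:st} in $\Lambda^2C'$ are
\[
  \sigma=q\,h_{1234}+r\,h_{1345}\,,\qquad
  \tau=q\,h_{1234}+r\,\frac{[34]}{[23]}\,h_{1235}\,.
\]
Set $u:=q[14][23]$ and $v:=r[15][34]$. Using the Pl\"ucker relation
$[12][34]-[13][24]=-[14][23]$, we obtain
\begin{align*}
 \kappa(\omega_3)&=r[34][15]-q[13][24]+\bigl(q[12]+r[15]\bigr)[34]\ =\ -u+2v\,,\\
 \kappa(\omega_4)&=q[23][14]+q[14][23]+r[34][15]\ =\ 2u+v\,.
\end{align*}
These two linear forms have determinant $-5$. So $S_1\cap V_1$ is zero over $\C$
and is a line in characteristic 5. By Proposition~\ref{prop:criterion}, the
problem is 5-defective.\qed

\section{Proof of Theorem \ref{thm:main} at good primes}

By Lemma~\ref{lem:number}, (ii) implies (iii). It remains to show that (i)
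implies (ii). Choose a coordinate $t$ in which the $t_i$ are finite, and set
$D:=t_1+\dots+t_s$ as a divisor. We identify the cotangent space at a point of a
flag variety with the annihilator in $\g^*$ of the Lie algebra of its stabilizer.
The first lemma holds in every characteristic.

\begin{lemma}\label{lem:higgs}
If a solution $f$ is not transverse, then there are $\xi_i\in\fb_i^\perp$, not
all zero, such that $\sum\xi_i=0$ and
\[
   \varphi(t)\ :=\ \sum_{i=1}^s\frac{\xi_i}{t-t_i}\ \in\ T^*_{f(t)}X
   \qquad\mbox{for all }t\notin D\,.
\]
\end{lemma}

\begin{proof}
A nonzero linear form on the cokernel of~\eqref{eq:ev} is a list of conormal
vectors $\xi_i\in\fb_i^\perp\cap T^*_{f(t_i)}X$ with
$\sum\langle\xi_i,v(t_i)\rangle=0$ for all $v\in H^0(f^*TX)$. By Serre duality,
the $\xi_i$ are the residues of a section of $f^*T^*X\otimes\omega_{\PP^1}(D)$.
This is a subbundle of $\g^*\otimes\omega_{\PP^1}(D)$. So the residues sum to
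zero, and the section is $\varphi(t)\,dt$.
\end{proof}

Now let $p$ be good. In type $A$ replace $G$ by $GL_n$, which has the same flag
varieties. We use the following standard facts (see~\cite[\S\S2, 5]{Ja}
and~\cite{Pr}). An invariant form identifies $\g^*$ with $\g$, and identifies the
annihilator of a parabolic subalgebra with its nilradical. There are finitely
many nilpotent orbits. For each nilpotent $e$, the map $G/G_e\to G\cdot e$ is an
isomorphism, where $G_e$ is the reduced centralizer. There is a parabolic
subgroup $Q\supset G_e$ whose nilradical contains $e$. Consequently, each
nilpotent orbit has an equivariant \emph{morphism}
\begin{equation}\label{eq:psi}
  \psi\colon G\cdot e\ \longrightarrow\ G/Q
  \qquad\mbox{with}\qquad \xi\in T^*_{\psi(\xi)}(G/Q)\,.
\end{equation}

Let $\mathcal N\subset T^*\B^s$ be the closed set of $(B_i,\xi_i)_i$ such that
$\sum\xi_i=0$ and $\varphi(t)$ is nilpotent for all $t\notin D$. The following
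proof is modeled on~\cite{La,Fa,Gi}, with~\eqref{eq:psi} in place of the
hypothesis of characteristic zero.

\begin{prop}\label{prop:cone}
We have $\dim\mathcal N\leq\dim\B^s$.
\end{prop}

\begin{proof}
Let $Z$ be a smooth dense open subset of a reduced component of $\mathcal N$.
The map $(z,t)\mapsto\varphi_z(t)$ sends a dense open subset of $Z\times\PP^1$
into one nilpotent orbit. Composing with~\eqref{eq:psi} gives a rational map
$\Psi$ from $Z\times\PP^1$ to $G/Q$. Its indeterminacy locus has codimension at
least 2, so after shrinking $Z$ it is a morphism. By continuity,
$\varphi_z(t)\,dt$ is a section of $\Psi_z^*T^*(G/Q)\otimes\omega_{\PP^1}(D)$.

Set $x_i(z):=\Psi(z,t_i)$. A vector $v\in T_zZ$ gives a section $d\Psi(v)$ of
$\Psi_z^*T(G/Q)$. Pair it with $\varphi_z(t)\,dt$. The residue theorem gives
\[
   \sum_i\langle\xi_i,\,dx_i(v)\rangle\ =\ 0\,.
\]
Shrink $Z$ so that each pair $(x_i,B_i)$ stays in one $G$-orbit of
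$G/Q\times\B$. These orbits are separable, by the Bruhat decomposition. So there
is $u_i\in\g$ which induces both $dx_i(v)$ and $dB_i(v)$, and
\[
  \langle\xi_i,\,dB_i(v)\rangle\ =\ \langle\xi_i,\,u_i\rangle
  \ =\ \langle\xi_i,\,dx_i(v)\rangle\,.
\]
Thus the canonical 1-form $\sum\langle\xi_i,dB_i\rangle$ of $T^*\B^s$ vanishes on
$Z$. So does its differential, which is the symplectic form. Hence
$\dim Z\leq\dim\B^s$.
\end{proof}

The set $\mathcal N$ is stable under scaling the $\xi_i$ simultaneously. Its
projectivization is proper over $\B^s$ and has smaller dimension than $\B^s$.
So there is a dense open subset of $\B^s$ over which $\mathcal N$ is the zero
section. Cotangent vectors to $X$ are nilpotent, so by Lemma~\ref{lem:higgs} all
solutions over this open set are transverse, for every $P$, $d$, and
$w_1,\dots,w_s$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Simple Schubert conditions}

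We prove Theorem~\ref{thm:simple}. For a nonempty set $I$ of simple roots, let
$P_I$ be the parabolic subgroup whose Levi subgroup has the simple roots not in
$I$, with signs as in Section 2. A Schubert divisor of $G/P$ is the preimage of a
Schubert divisor of some $G/P_\alpha$. We say that it has \emph{type} $\alpha$.

\begin{lemma}\label{lem:span}
If $p>m$, then the conormal vectors at $o$ to the codimension $1$ cells through
$o$ span the cotangent space of $G/P_\alpha$.
\end{lemma}

\begin{proof}
These vectors are the $P_\alpha$-translates of the coordinate of $e_\alpha$ on
$\g/\fp_\alpha$. Their common kernel is a submodule, hence a sum of root spaces,
and it does not contain $e_\alpha$. Suppose it contains $e_\beta$. There is a
chain of roots from $\beta$ down to $\alpha$ in which each step subtracts a
simple root. The corresponding structure constants are nonzero integers of
absolute value at most $m$. So the kernel contains $e_\alpha$, a contradiction.
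\end{proof}

Let $Z\subset M_d$ be defined by two arbitrary Schubert conditions, imposed at
$0$ and $\infty$ with opposite flags. Since $\fb_1^\perp\cap\fb_2^\perp=0$,
Lemma~\ref{lem:higgs} shows that $Z$ is smooth of the expected dimension in every
characteristic. For $P_I\supset P$, let $\rho_I\colon Z\to\Mor(\PP^1,G/P_I)$ be
composition with the projection.

\begin{lemma}\label{lem:sep}
At a general point of a component $Z_0$ of $Z$, the rank of $d\rho_I$ is
$\dim\rho_I(Z_0)$.
\end{lemma}

\begin{proof}
Let $Z'$ be a smooth variety which is open and dense in the closure of
$\rho_I(Z_0)$ and is contained in $\rho_I(Z_0)$. Let $L$ be the Levi quotient of $P_I$.
Over $Z'$ we have a family of $L$-bundles on $\PP^1$ with Borel reductions at $0$
and $\infty$. The $Z'$-scheme $\rho_I^{-1}(Z')$ depends only on this family. It
parameterizes sections of the associated $P_I/P$-bundles which have a given
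degree and given positions relative to the two reductions.

Over an algebraically closed field, every $L$-bundle with two such reductions is
induced from a $T$-bundle with $T$-fixed reductions. This is the Birkhoff
decomposition of the loop group of $L$ with respect to two opposite Iwahori
subgroups. The automorphism group scheme of such an object is smooth, since its
Lie algebra is spanned by that of $T$ and by vectors $t^ke_\beta$ tangent to
additive subgroups. Thus the geometric generic member of our family is defined
over $\K$, and the family becomes constant after a separable extension of the
function field of $Z'$. So, generically and \'etale locally on $Z'$, the map
$\rho_I^{-1}(Z')\to Z'$ is the projection of a product, and its differential is
surjective. As $Z_0$ is reduced and open in $Z$, a dense open subset of $Z_0$ is
an open subscheme of $\rho_I^{-1}(Z')$. The lemma follows.
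\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:simple}$]
Suppose $p>m$. Adding open cells as conditions if necessary, and using the actions of $G$
and $PGL_2$, we may assume that the problem imposes $l=\dim Z$ simple conditions
on $Z$, of types $\alpha_1,\dots,\alpha_l$. Fix a component $Z_0$. The variety
$\mathcal Y$ of tuples $(f,(t_j,B_j)_j)$, where $f\in Z_0$ satisfies these
conditions, is smooth and irreducible. It has the same dimension as
$(\PP^1\times\B)^l$. If it does not dominate this space, then $Z_0$ contains no
solution for general data. Otherwise, it suffices to find one point of
$\mathcal Y$ at which the $l$ conormal vectors are independent on $T_fZ_0$.
Indeed, the locus where they are dependent then has smaller dimension, and so
misses the general fibre.

Take $f\in Z_0$ general. Let $\Sigma_j\subset T_f^*Z_0$ be the set of conormal
vectors to all conditions of type $\alpha_j$ satisfied by $f$, at all points of
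$\PP^1$. For a nonempty $J\subset\{1,\dots,l\}$, set
$I:=\{\alpha_j\mid j\in J\}$. The variety $G/P_I$ embeds in
$\prod_{\alpha\in I}G/P_\alpha$. So by Lemma~\ref{lem:span}, the common kernel of
the $\Sigma_j$ for $j\in J$ is $\ker d\rho_I$. By Lemma~\ref{lem:sep},
\[
  \dim\operatorname{span}\bigcup_{j\in J}\Sigma_j
  \ =\ \dim\rho_I(Z_0)\ \geq\ |J|\,.
\]
The inequality follows from dominance, since $|J|$ general conditions of
codimension 1 are satisfied by some point of $\rho_I(Z_0)$. By Rado's
theorem~\cite{Ra}, these inequalities imply that the sets $\Sigma_j$ have
linearly independent representatives. This gives the required point.

Suppose $p\leq m$. For $G_2$, the problems of \S\ref{sec:rank2} have only simple
conditions. Otherwise $p=2$ and the diagram of $G$ contains $B_2$. As in
Lemma~\ref{lem:levi}, the three-dimensional quadric is then a Schubert variety
$Q/P$ of some $G/P$. Let $\alpha$ be the simple root of $B_2$ which defines this
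quadric. For a general flag $B$, the Schubert divisor of type $\alpha$ is cut out
on $Q/P$ by a nonzero section of $\OO(1)$ which is an eigenvector of $B\cap Q$.
It therefore restricts to a Schubert divisor of the quadric. By
\S\ref{sec:rank2}, three such divisors meet on $Q/P$, but never transversally.
\end{proof}

\begin{thebibliography}{Be2}

\bibitem[AO]{AO} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz
schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001), 89--100.

\bibitem[Be1]{Be1} P.~Belkale, \emph{Geometric proofs of Horn and saturation
conjectures}, J. Algebraic Geom. \textbf{15} (2006), 133--173.

\bibitem[Be2]{Be2} P.~Belkale, \emph{Quantum generalization of the Horn
conjecture}, J. Amer. Math. Soc. \textbf{21} (2008), 365--408.

\bibitem[BK]{BK} P.~Belkale and S.~Kumar, \emph{Eigenvalue problem and a new
product in cohomology of flag varieties}, Invent. Math. \textbf{166} (2006),
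185--228.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Stable $G$-bundles and projective
connections}, J. Algebraic Geom. \textbf{2} (1993), 507--568.

\bibitem[FP]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and
quantum cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 45--96.

\bibitem[Gi]{Gi} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian},
Duke Math. J. \textbf{109} (2001), 511--519.

\bibitem[HY]{HY} R.~Hodges and H.~Yin, \emph{The weight of three flags},
arXiv:2612.45309.

\bibitem[Ho]{Ho} N.~Hoffmann, \emph{On moduli stacks of $G$-bundles over a
curve}, in Affine flag manifolds and principal bundles, Birkh\"auser, 2010,
155--163.

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Nilpotent orbits in representation
theory}, in Lie theory, Progr. Math. \textbf{228}, Birkh\"auser, 2004, 1--211.

\bibitem[Kl]{Kl} S.~Kleiman, \emph{The transversality of a general translate},
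Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[La]{La} G.~Laumon, \emph{Un analogue global du c\^one nilpotent},
Duke Math. J. \textbf{57} (1988), 647--671.

\bibitem[Pr]{Pr} A.~Premet, \emph{Nilpotent orbits in good characteristic and
the Kempf--Rousseau theory}, J. Algebra \textbf{260} (2003), 338--366.

\bibitem[Ra]{Ra} R.~Rado, \emph{A theorem on independence relations},
Quart. J. Math. Oxford \textbf{13} (1942), 83--89.

\bibitem[So]{So} F.~Sottile, \emph{Elementary transversality in the Schubert
calculus in any characteristic}, Michigan Math. J. \textbf{51} (2003), 651--666.

\bibitem[Va]{Va} R.~Vakil, \emph{Schubert induction}, Ann. of Math. (2)
\textbf{164} (2006), 489--512.

\end{thebibliography}

\end{document}
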